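\documentclass{llncs}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\newcommand{\PERT}{\textsc{Perturb}}
\newcommand{\PF}{\textsc{Perturb-Forget}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}

\begin{document}
\title{Smooth and Competitive Algorithms for the $k$-Server Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study how the cost of an online $k$-server algorithm reacts to edits of its request sequence. Already in paging, one edit can cost every competitive deterministic algorithm $k+1$ faults, and the classical $O(\log k)$-competitive algorithms admit no additive bound at all.

We show that polylogarithmic competitiveness and polylogarithmic smoothness can be achieved together on every finite metric space. For $n$ points, diameter $D$, aspect ratio $\Delta$ and any $k$, our randomized algorithm is $O(\log^2 n\log\log n)$-competitive. One edit changes its expected costs on the individual requests by a total of $D\cdot\mathrm{polylog}(n\Delta)$, counted in absolute value. For weighted paging, a bound of this kind holds for the actual pattern of hits and faults.

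The algorithm follows the minimizer of a randomly perturbed work function, and it discards old requests once they matter for only a few servers. The first ingredient alone gives a short new proof of a polylogarithmic competitive ratio.
\end{abstract}

\section{Introduction}

Competitive analysis compares an online algorithm with the optimum on the same input. It says little about what happens when the input changes. Reineke and Salinger~\cite{RS} raised this second question for paging. Their motivation comes from real-time systems, where a timing bound derived for a program in isolation has to survive interrupts and co-running programs. They call an algorithm \emph{smooth} if each insertion, deletion or substitution of a request adds at most a fixed number $\beta$ of faults.

In their results, the algorithms that compete best are not smooth. With a cache of size $k$, every competitive deterministic algorithm has $\beta\ge k+1$. The $O(\log k)$-competitive algorithms \textsc{Partition}, \textsc{Equitable} and \textsc{Mark} have no finite $\beta$. Their \textsc{Smoothed-LRU} lowers $\beta$ by giving up competitiveness. Their \textsc{LRU-Random} is proved to be $k$-competitive, and to have $\beta<k+1$ for $k=2$. Must the exponential gain from randomization be paid for with sensitivity to the input? Can the effect of an edit be far smaller than $k$? Does the answer extend beyond paging?

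We answer these questions for the $k$-server problem on an arbitrary $n$-point metric space. We give an algorithm, \PF, that is $O(\log^2 n\log\log n)$-competitive. As a function of $n$, this is optimal up to the factor $\log\log n$. One edit changes its expected cost by $O(D\log^{10}(n\Delta))$, where $D$ is the diameter and $\Delta$ is the aspect ratio. The bound depends neither on $k$ nor on the length of the sequence.

The guarantee holds request by request: it bounds the sum of the absolute changes of the expected costs. It therefore applies to every subset of the requests, such as those issued by one program. For weighted paging we prove more. Two runs with the same random choices disagree about hits and faults only on requests of small expected total weight. In particular, the requests that a cache passes on to the next level of memory change in few places.

The algorithm is built in two steps. \PERT{} draws one random Lipschitz function $\theta$ on the points and always occupies the configuration that minimizes the work function plus $\theta$. Integration by parts expresses its expected cost on a request as a weighted average of the increase of this minimum. On a tree of small depth the weights are small, and the increases telescope. No fractional solution and no rounding are involved.

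Nothing makes \PERT{} forget an edit, so \PF{} discards old requests from time to time. The difficulty is that an edit can also change \emph{when} this happens, which might displace up to $k$ servers. We discard history only after a block of requests in which the marginal values of additional servers have a gap at some scale $m$. We prove that the history before such a block matters for only $O(m)$ servers. We then choose the blocks so that an edit changes only $O((\log n)/m)$ blocks of each type in expectation. The two factors of $m$ cancel.

Table~\ref{tab} collects the results. Our bounds are in terms of $n$ rather than $k$, \PF{} is not lazy, and we have not optimized the exponents.

\begin{table}
\centering
\caption{Competitiveness and smoothness. In the last row there are $n$ pages with weights in $[1,W]$.\label{tab}}
\begin{tabular}{l|c|c|l}
\textbf{Algorithm} & \textbf{Ratio} & \textbf{Effect of one edit} & \textbf{Measured on}\\\hline\hline
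Deterministic competitive paging~\cite{RS} & $\ge k$ & $\ge k+1$ & total cost\\
\textsc{Partition}, \textsc{Equitable}, \textsc{Mark}~\cite{RS} & $\Theta(\log k)$ & unbounded & total cost\\\hline
Padded \PERT, any metric & $O(\log^2 n\log\log n)$ & $O(D\log n\log\log n)$ & total cost\\
\PF, any metric & $O(\log^2 n\log\log n)$ & $O(D\log^{10}(n\Delta))$ & each request\\
\PF, weighted paging & $O(\log n)$ & $O(W\log^{9}(nW))$ & each fault
\end{tabular}
\end{table}

\section{Related Work}

\subsection{Notions of Smoothness}

The closest work is~\cite{RS}, whose definition we strengthen. For a general $c$-competitive algorithm, that paper bounds the cost after an edit by $c$ times the original cost plus a constant. We know of no published algorithm with ratio $o(k)$ for which an edit costs $o(kD)$. The stability of offline algorithms under changes of the input is studied by Varma and Yoshida~\cite{VY} and by Kumabe and Yoshida~\cite{KY}. Colussi~\cite{Col} and Pacut et al.~\cite{Pac} consider competitive algorithms that discard history. Their concern is memory, whereas we need the times of discarding to be stable under edits.

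\subsection{The $k$-Server Problem}

In the $k$-server problem~\cite{MMS}, each request is a point to which one of $k$ servers must be brought, and the cost is the distance traveled. Paging corresponds to a uniform metric and weighted paging to a star. The work function algorithm is $(2k-1)$-competitive~\cite{KP}, and a recent preprint shows that it is $k$-competitive~\cite{CKZ}. With randomization, weighted paging has ratio $O(\log k)$~\cite{BBN}. Bansal et al.~\cite{BBMN} gave the first polylogarithmic ratio for general metrics, and Bubeck et al.~\cite{BCLLM} improved it to $O(\log^2k\log n)$. A recent preprint obtains $O(\log^2k)$~\cite{OAI}, matching the lower bound of~\cite{BCR} on $k+1$ points. We do not improve on that ratio. These works do not address smoothness.

Several of our tools have a history. Random perturbations of a cumulative objective are standard in online learning~\cite{KV}, where they are also analyzed by integration by parts~\cite{ALST}. Sellke~\cite{Sel} averages minimizers of a linearly perturbed work function to chase convex bodies. We combine this idea with the quasiconvexity of the work function~\cite{KP}. Our domination relation is in the spirit of Shapley's theorem on substitutes and complements~\cite{Sha} and of quotients of valuated matroids~\cite{BEZ}. Cutting a sequence at random marks of many densities recalls skip lists~\cite{Pugh}. The marking probabilities follow a ramp in the age of a request, as in \textsc{Smoothed-LRU}~\cite{RS}, with the exponential shape of~\cite{BBN}.

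\section{Smoothness of $k$-Server Algorithms}

Let $(V,d)$ have $n$ points, diameter $D$ and smallest distance $D/\Delta$, and let $2\le k<n$. A \emph{$j$-configuration} is a multiset of $j$ points. We use $+$, $-$ and $\subseteq$ for multisets, write $\theta(X)=\sum_{x\in X}\theta(x)$ for a function $\theta$ on $V$, and let $d(X,Y)$ be the cost of a cheapest perfect matching. If $X$ and $Y$ differ in at most $\rho$ points, then $d(X,Y)\le\rho D$.

The servers start in a configuration $X_0$. An algorithm answers a request with finitely many moves, after which the requested point must be occupied, and it pays for all of them. It is \emph{lazy} if it moves only when the request is unoccupied, and then just one server to the request. Request sequences do not depend on the algorithm's random choices. All our competitive ratios hold without an additive term.

To align sequences, we allow \emph{blanks} $\bot$, which algorithms ignore. Two sequences have edit distance at most $\delta$ exactly if blanks can be inserted so that they have equal length and differ in at most $\delta$ positions. For $\sigma=r_1,\dots,r_T$, let $A_t(\sigma)$ be the expected cost of algorithm $A$ at position $t$, and let $A(\sigma)=\sum_tA_t(\sigma)$. Following~\cite{RS}, $A$ is \emph{$(1,\delta\beta)$-smooth} if $A(\sigma')\le A(\sigma)+\delta\beta$ for all $\delta$ and all $\sigma,\sigma'$ at edit distance $\delta$.

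\begin{definition}[Strong smoothness]
An algorithm $A$ is \emph{strongly $\beta$-smooth} if, for all $\delta$ and all sequences $\sigma,\sigma'$ of equal length that differ in $\delta$ positions,
\[\sum_t|A_t(\sigma)-A_t(\sigma')|\le\delta\beta .\]
\end{definition}

Strong $\beta$-smoothness implies $(1,\delta\beta)$-smoothness. A factor $D$ in $\beta$ is unavoidable in general, since a single request can cost $D$.

An \emph{elementary edit} at position $e$ turns $\sigma$ into $\sigma'$ by replacing the blank $r_e=\bot$ with a point $r$. Any change of one position consists of at most two elementary edits, applied forwards or backwards. By the triangle inequality it suffices to analyze elementary edits, at the loss of a factor $2$.

\section{Smoothness of Work Functions}

This section is deterministic and applies to every metric.

\subsection{Schedules and the Value of a Server}

An interval $I=(a,b]$ consists of the positions $a+1,\dots,b$. A \emph{$j$-schedule} on $I$ specifies the locations of $j$ servers at times $a,\dots,b$, such that $r_t$ is occupied at each non-blank $t\in I$. Its \emph{first} and \emph{last} configurations are those at times $a$ and $b$. Let $f_j(I)$ be the least cost of a $j$-schedule on $I$, with a free choice of the first configuration. For $j\ge2$, the value of the $j$th server is
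\[\lambda_j(I)=f_{j-1}(I)-f_j(I)\ge0 .\]

We regard schedules as flows. For each point $x$ and time $t$ there is a \emph{rest arc} $(x,t)$ of cost $0$. For all $x,y$ there is an arc of cost $d(x,y)$ from the head of $(x,t-1)$ to the tail of $(y,t)$. The tails at time $a$ form the \emph{left boundary}, and the heads at time $b$ form the \emph{right boundary}. Schedules are the non-negative integral flows from left to right with at least one unit on each arc $(r_t,t)$, $t\in I$.

For schedules $F,F'$, the multigraph $F-F'$ has one copy of an arc for each unit by which $F$ exceeds $F'$ on it, and one reversed copy for each unit by which $F'$ exceeds $F$. Degrees are balanced off the boundary, so $F-F'$ decomposes into cycles and paths with both ends on the boundary. To \emph{exchange} a path is to subtract it from $F$ and add it to $F'$. On each arc, the new flow values lie between the old ones and have the same sum. Hence exchanging arc-disjoint paths yields two schedules of the same total cost.

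A path from the left to the right boundary is \emph{forward}. Exchanging it transfers one point of the first configuration, and one point of the last, from $F$ to $F'$. If $F$ has more servers than $F'$, then there is a forward path.

\begin{lemma}[Adding and removing a server]\label{lem:add}
Let $F$ be a $j$-schedule on $I$.
\begin{enumerate}
\item[(a)] Some $(j+1)$-schedule of cost at most $\cost(F)-\lambda_{j+1}(I)$ has first and last configurations that contain those of $F$.
\item[(b)] If $j\ge2$, some $(j-1)$-schedule of cost at most $\cost(F)+\lambda_j(I)$ has first and last configurations contained in those of $F$.
\item[(c)] $\lambda_j(I)$ is non-increasing in $j$.
\item[(d)] If $I$ is split into intervals $I_1,\dots,I_q$, then $|\lambda_j(I)-\sum_i\lambda_j(I_i)|\le(q-1)D$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), let $F^*$ be an optimal $(j+1)$-schedule and exchange a forward path of $F^*-F$. Then $F^*$ becomes a $j$-schedule, so its cost rises by at least $\lambda_{j+1}(I)$. The cost of $F$ drops by the same amount. For (b), use a forward path of $F-F^*$, where $F^*$ is an optimal $(j-1)$-schedule. The cost of $F^*$ drops by at most $\lambda_j(I)$. For (c), exchanging a forward path between optimal schedules with $j+1$ and $j-1$ servers gives $2f_j\le f_{j-1}+f_{j+1}$.

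For (d), restrict an optimal $(j-1)$-schedule on $I$ to each $I_i$ and apply (a). At each junction the resulting configurations differ in at most one point, so the pieces can be joined at cost $D$ each. Thus $f_j(I)\le f_{j-1}(I)-\sum_i\lambda_j(I_i)+(q-1)D$. The other inequality follows in the same way from an optimal $j$-schedule and (b).\qed
\end{proof}

A \emph{scale} is a number $m\in\{1,2,4,\dots\}$ with $m\le n$. Define
\[\tau(I)=\lambda_{k+1}(I),\qquad
\bar\lambda_m(I)=\frac1m\sum_{j=k+m}^{k+2m-1}\lambda_j(I)=\frac{f_{k+m-1}(I)-f_{k+2m-1}(I)}{m},\qquad
\gap_m(I)=\bar\lambda_m(I)-\bar\lambda_{2m}(I).\]
The quantity $\tau(I)$ will serve as a measure of elapsed time. By Lemma~\ref{lem:add}(d) it is almost additive. It is $0$ on a single position, so appending a position raises it by at most $D$.

\begin{lemma}[Gaps]\label{lem:gaps}
For every interval $I$ and scale $m$:
\begin{enumerate}
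\item[(a)] $\gap_m(I)\ge0$, the gaps at all scales sum to $\tau(I)$, and $m\cdot\gap_m(I)\le f_k(I)\le n\tau(I)$.
\item[(b)] $\gap_m(I)\ge\gap_m(J)-4D$ for every interval $J\subseteq I$.
\item[(c)] If $\gap_m(I)>0$, then at least $k+m$ distinct points are requested in $I$.
\item[(d)] An elementary edit changes $\gap_m(I)$ by at most $3D/m$ and $\tau(I)$ by at most $2D$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $f_j(I)=0$ exactly if $I$ contains at most $j$ distinct points. This gives (c), and it shows that $\bar\lambda_{2m}=0$ at the largest scale. Part (a) now follows from Lemma~\ref{lem:add}(c) and $\bar\lambda_1=\tau$. For (b), split $I$ into $J$ and at most two other intervals, and apply Lemma~\ref{lem:add}(d) to $\bar\lambda_m$ and $\bar\lambda_{2m}$. For (d), an elementary edit raises each $f_j(I)$ by an amount in $[0,2D]$, since a detour serves the new request.\qed
\end{proof}

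\subsection{Work Functions and Their Minimizers}

For $1\le s\le t$, let $w^j_{s,t}(X)$ be the least cost of a $j$-schedule on $(s,t]$, followed by a move to $X$. We treat this last move as an additional blank step of the flow. We write $w_{s,t}$ for $w^k_{s,t}$. The usual work function $w_{0,t}$ is defined in the same way, except that the schedule must start in $X_0$. We call $s$ the \emph{window start}. We also use the variant in which one additional server appears at the tail of a rest arc $(r,e)$, where $s<e\le t$.

Each of these families $(w_t)$ is called a \emph{work function}. It is $1$-Lipschitz with respect to $d$, it does not change at blanks, and otherwise
\begin{equation}\label{eq:rec}
w_t(X)=\min_{Y\ni r_t}\ w_{t-1}(Y)+d(Y,X).
\end{equation}
When two flows have the same window start and start with equally many servers, we merge the left boundary into one node. Their difference is balanced at that node. Exchanges through it are harmless, because the first configuration is free for $s\ge1$ and the flows agree at time $0$ for $s=0$.

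A function $\theta:V\to\mathbb R$ is \emph{admissible} if $|\theta(x)-\theta(y)|<d(x,y)$ for all $x\ne y$. For a work function $(w_t)$, put
\[G_t=\min_X\ w_t(X)+\theta(X),\qquad g_t=G_t-G_{t-1},\]
and let $X_t$ be the minimizer. Subscripts and accents on $w$ carry over to $G$, $g$ and $X$. In this section $\theta$ is admissible and minimizers are assumed to be unique. For our random $\theta$ this holds almost surely. By~\eqref{eq:rec} and admissibility,
\begin{equation}\label{eq:constrained}
G_t=\min_{X\ni r_t}\ w_{t-1}(X)+\theta(X),
\end{equation}
and this minimum is attained at $X_t$. In particular, $r_t\in X_t$ and $g_t\ge0$.

\begin{lemma}[One server moves; cf.~\cite{KP}]\label{lem:swap}
If $r_t\in X_{t-1}$, then $X_t=X_{t-1}$. Otherwise $X_t=X_{t-1}-y+r_t$ for some point $y$.
\end{lemma}
\begin{proof}
The first claim follows from~\eqref{eq:constrained}. For the second, let $F$ and $F'$ be optimal flows for $w_{t-1}(X_t)$ and $w_{t-1}(X_{t-1})$. Some path of $F-F'$ ends at the point $r_t$ of the right boundary, and it starts at another point $y$ of that boundary. Exchanging it shows that the values of $w_{t-1}+\theta$ at $X_{t-1}-y+r_t$ and $X_t+y-r_t$ sum to at most $G_{t-1}+G_t$. The second value is at least $G_{t-1}$. So $X_{t-1}-y+r_t$ attains the minimum in~\eqref{eq:constrained}.\qed
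\end{proof}

\subsection{Comparing Work Functions}

We compare two work functions by finding a third one, with a few more servers, that lies above both.

\begin{definition}[Domination]
Let $w$ be a function on $k$-configurations and $w^+$ a function on $(k+\rho)$-configurations. Then $w^+$ \emph{dominates} $w$, with $\rho$ extra servers, if for all $X$ and $X^+$ there is a $k$-configuration $Y\subseteq X^+$ with
\[w(Y)+w^+(X^+-Y+X)\le w(X)+w^+(X^+).\]
\end{definition}

We establish domination by the following exchange. Let $F$ and $F^+$ be optimal flows for $w(X)$ and $w^+(X^+)$, and suppose that
\begin{equation}\label{eq:star}
\text{every path of $F-F^+$ that ends on the right boundary also starts there.}
\end{equation}
Exchange all these paths. Then $F$ loses every point that $X$ has in excess of $X^+$, and it gains only points that $X^+$ has in excess of $X$. So $F$ now ends in some $Y\subseteq X^+$, while $F^+$ ends in $X^+-Y+X$. The total cost is unchanged, as required.

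\begin{lemma}[An edit is worth one server]\label{lem:edit}
Let $\sigma'$ arise from $\sigma$ by an elementary edit at $e$, and let $s<e$. There is a work function $(w^+_t)_{t\ge e}$ that dominates $w_{s,t}$ for both $\sigma$ and $\sigma'$, with one extra server, at all $t\ge e$.
\end{lemma}
\begin{proof}
Let $r$ be the new request. Obtain $w^+_t$ from $w_{s,t}$ for $\sigma$ by letting an additional server appear at the tail of $(r,e)$. This server uses the arc $(r,e)$, so $F^+$ serves both $\sigma$ and $\sigma'$. Exchanges therefore preserve feasibility for whichever sequence $F$ serves. Off the right boundary, the only unbalanced node of $F-F^+$ is the tail of $(r,e)$, and a path ends there. Hence all paths start on the right boundary, and~\eqref{eq:star} holds.\qed
\end{proof}

\begin{lemma}[The past before a gap is worth few servers]\label{lem:gapdom}
Let $B=(a,b]$ with $a\ge1$ and $\gap_m(B)>4D$. Then $w^{k+4m}_{a,t}$ dominates $w_{s,t}$ for all $s\le a$ and $t\ge b$.
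\end{lemma}
\begin{proof}
Restrict $F$ to the times from $a$ on, and do not merge the left boundary. It suffices to show that $F-F^+$ has no forward path. Then~\eqref{eq:star} holds, and the exchange leaves the earlier part of $F$ untouched.

Suppose there is a forward path. Its part up to the first head of a rest arc at time $b$ is a forward path for the restrictions $F_B$ and $F^+_B$ to $B$. Exchange this part, and let $\gamma$ be the signed cost transferred. We obtain a $(k-1)$-schedule on $B$ of cost $\cost(F_B)-\gamma$ and a $(k+4m+1)$-schedule of cost $\cost(F_B^+)+\gamma$.

Use Lemma~\ref{lem:add} to add a server to the first and to remove one from the second. The results have costs at most
\[\cost(F_B)-\gamma-\lambda_k(B)\qquad\text{and}\qquad\cost(F_B^+)+\gamma+\lambda_{k+4m+1}(B).\]
Their first and last configurations differ from those of $F_B$ and $F_B^+$ in at most one point each. So each can be spliced into its original flow at an extra cost of at most $2D$, by rerouting one server at time $a+1$ and one at time $b+1$. The original flows are optimal, so
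\[-\gamma-\lambda_k(B)\ge-2D\qquad\text{and}\qquad\gamma+\lambda_{k+4m+1}(B)\ge-2D .\]
Adding these gives $\gap_m(B)\le\lambda_k(B)-\lambda_{k+4m+1}(B)\le4D$, a contradiction.\qed
\end{proof}

\begin{lemma}[Consequences of domination]\label{lem:dom}
Let $(w_t)$ and $(w_t^+)$ be work functions that receive the same requests in $I=(a,b]$. Suppose that $w_t^+$ dominates $w_t$, with $\rho$ extra servers, for $a\le t\le b$.
\begin{enumerate}
\item[(a)] $X_t\subseteq X_t^+$ for $a\le t\le b$.
\item[(b)] $g_t\ge g_t^+$ for $t\in I$, and $\sum_{t\in I}(g_t-g_t^+)\le\rho\,(\tau(I)+2D)$.
\item[(c)] If $(\tilde w_t)$ satisfies the same assumptions as $(w_t)$, then $\sum_{t\in I}g_t\le\sum_{t\in I}\tilde g_t+4\rho D$.
\end{enumerate}
\end{lemma}
\begin{proof}
The exchange in the definition of domination preserves the sum of the $\theta$-values.

(a) Apply domination to $X_t$ and $X_t^+$. Both resulting configurations must be minimizers, so $Y=X_t$.

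(b) Apply domination at time $t-1$ to $X_t$ and $X^+_{t-1}$. The resulting $(k+\rho)$-configuration contains $X_t$, and hence $r_t$. By~\eqref{eq:constrained} we get $G_{t-1}+G_t^+\le G_t+G^+_{t-1}$, that is, $g_t^+\le g_t$.

For the sum, write $G_b^+=w_a^+(X^+)+\cost(F^+)+\theta(Z^+)$, where $F^+$ is a schedule on $I$ from $X^+$ to $Z^+$. Apply Lemma~\ref{lem:add}(b) $\rho$ times. By Lemma~\ref{lem:add}(c), this gives a $k$-schedule from some $Y'\subseteq X^+$ to some $Z\subseteq Z^+$ of cost at most $\cost(F^+)+\rho\tau(I)$. Domination at time $a$, applied to $X_a$ and $X^+$, gives $Y\subseteq X^+$. Put $C=X^+-Y$. Since $d(Y,Y')\le\rho D$,
\begin{align*}
G_b&\le w_a(Y)+\rho D+\cost(F^+)+\rho\tau(I)+\theta(Z),\\
G_a^+&\le w_a^+(X_a+C)+\theta(X_a)+\theta(C).
\end{align*}
Add these inequalities, and use domination and $\theta(C)-\theta(Z^+-Z)\le\rho D$. The result is $G_b+G_a^+\le G_a+G_b^+ +\rho(\tau(I)+2D)$.

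(c) Fix a $\rho$-configuration $C$. Apply domination at time $a$ to arbitrary $X$ and $Z+C$. The configuration $Y$ differs from $Z$ in at most $\rho$ points, and $Z+C-Y$ has $\rho$ points. By the Lipschitz property,
\[w_a(Z)-w_a(X)\le w_a^+(Z+C)-w_a^+(X+C)+2\rho D .\]
Add the same inequality for $\tilde w_a$ with $X$ and $Z$ swapped. It follows that all values of $w_a-\tilde w_a$ lie in an interval of length $4\rho D$. By~\eqref{eq:rec}, the values of $w_b-\tilde w_b$ lie in the same interval. Hence so do $G_a-\tilde G_a$ and $G_b-\tilde G_b$.\qed
\end{proof}

\section{Smoothness of Randomized Algorithms on Trees}\label{sec:trees}

In this section $d$ is the path metric of a tree with vertex set $V$ and root $o$, in which every root path has at most $h$ edges. For $v\ne o$, let $\ell_v>0$ be the length of the edge from $v$ to its parent. Let $P(x)$ be the set of vertices other than $o$ on the path from $o$ to $x$.

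\subsection{A Competitive Algorithm: \PERT}

Put $p=1+\ln(h+1)$, $M=2\ln(n2^{h+1})$ and $R=4M^{1/p}$. For $u\in\mathbb R^V$, define
\[\theta_u(x)=\frac1R\sum_{v\in P(x)}(u_o+u_v)\,\ell_v .\]
This function is admissible in the open cube $\|u\|_\infty<R/2$. Call $\xi\in\mathbb R^V$ a \emph{path direction} if $\|\xi\|_\infty\le2R$ and $\xi$ is supported on $P(r)\cup\{o\}$ for some $r$. We need a distribution on the cube that changes slowly in all path directions at once.

\begin{lemma}[The perturbation]\label{lem:noise}
There are a Lipschitz probability density $\pi$ and a function $S\ge0$, both vanishing outside the cube, such that $|\partial_\xi\pi|\le S$ almost everywhere for every path direction $\xi$, and
\[\int S(u)\,du\ \le\ \kappa:=8+48\,pM=O\big((h+\log n)\log(2h)\big).\]
\end{lemma}
\begin{proof}
Let $\varphi$ be the probability density proportional to $\exp(-\sum_v|u_v|^p)$, and let $U=\max_r\sum_{v\in P(r)\cup\{o\}}|u_v|^p$. Under $\varphi$ the coordinates are independent and $\E\exp(|u_v|^p/2)=2^{1/p}\le2$. Thus $\E\exp(U/2)\le n2^{h+1}$, and Jensen's inequality gives $\E U\le M$.

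Let $\chi(u)=\max\{0,1-2\|u\|_\infty/R\}$. Since $\|u\|_\infty\le U^{1/p}$, we have $\E\chi\ge1-2M^{1/p}/R=1/2$. Put $\pi=\chi\varphi/\E\chi$. For a path direction $\xi$ we have $|\partial_\xi\chi|\le4$. By H\"older's inequality and $(h+1)^{1/p}\le3$,
\[|\partial_\xi\varphi|\le2Rp\,\varphi\sum_{v\in P(r)\cup\{o\}}|u_v|^{p-1}\le6Rp\,U^{1-1/p}\,\varphi .\]
So we may take $S=2\varphi\cdot(4+6Rp\,U^{1-1/p})$ in the cube. By Jensen's inequality, its integral is at most $8+12RpM^{1-1/p}=\kappa$.\qed
\end{proof}

From now on $u$ is drawn from $\pi$ and $\theta=\theta_u$. The algorithm \PERT{} draws $u$ once, and after request $t$ it occupies the minimizer $X_{0,t}$ of $w_{0,t}+\theta$. By admissibility, $X_{0,0}$ is the initial configuration.

\begin{lemma}[Cost formula]\label{lem:cost}
For every work function, the minimizers are almost surely unique, and for every path direction $\xi$,
\begin{equation}\label{eq:parts}
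\E[\theta_\xi(X_{t-1})-\theta_\xi(X_t)]=\int g_t\,\partial_\xi\pi\,du .
\end{equation}
There is a path direction $\xi$, depending only on $r_t$, for which the left-hand side equals $\E\,d(X_{t-1},X_t)$.
\end{lemma}
\begin{proof}
As a function of $u$, $G_t$ is a minimum of finitely many affine functions, one for each configuration. Their gradients are distinct, because the numbers of servers in the subtrees determine a configuration of given size. So almost everywhere the minimizer is unique and $\partial_\xi G_t=\theta_\xi(X_t)$. The left-hand side of~\eqref{eq:parts} is therefore $-\int\pi\,\partial_\xi g_t$. Both $g_t$ and $\pi$ are Lipschitz and $\pi$ has compact support, so we may integrate by parts.

For the last claim, let $\xi_o=R$, let $\xi_v=-2R$ for $v\in P(r_t)$, and let all other entries be $0$. Then $\theta_\xi(x)=d(r_t,x)-d(r_t,o)$. By Lemma~\ref{lem:swap}, $\theta_\xi(X_{t-1})-\theta_\xi(X_t)$ is the distance traveled by the one server that moves.\qed
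\end{proof}

\begin{theorem}[Competitiveness of \PERT]\label{thm:pert}
\PERT{} is lazy and $2\kappa$-competitive.
\end{theorem}
\begin{proof}
Laziness is Lemma~\ref{lem:swap}. Let $X^*$ be the last configuration of an optimal solution. For every admissible $\theta$,
\begin{equation}\label{eq:tele}
\sum_tg_{0,t}=G_{0,T}-G_{0,0}\le\OPT+\theta(X^*)-\theta(X_0)\le2\,\OPT .
\end{equation}
Since $g_{0,t}\ge0$, Lemmas~\ref{lem:noise} and~\ref{lem:cost} bound the expected cost by $\int\sum_tg_{0,t}\,S\,du\le2\kappa\,\OPT$.\qed
\end{proof}

The same formula makes the total cost smooth, provided that we are willing to waste moves.

\begin{corollary}[Smoothness of padded \PERT]\label{cor:pad}
There is a $2\kappa$-competitive algorithm that is $(1,2\kappa\delta D)$-smooth.
\end{corollary}
\begin{proof}
After serving request $t$, let \PERT{} make a random number of round trips so that its expected cost is exactly $\int g_{0,t}\,S\,du$. The total is $\int(G_{0,T}-G_{0,0})\,S\,du$. An elementary edit raises $G_{0,T}$ by an amount in $[0,2D]$, so any single edit changes it by at most $2D$.\qed
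\end{proof}

This argument controls only the sum of the costs. It does not prevent an edit from shifting costs between requests indefinitely. Strong smoothness requires the algorithm to forget.

\subsection{A Competitive and Smooth Algorithm: \PF}

The \emph{age} $\alpha_t$ of a request is the number of distinct points requested strictly between the previous request to $r_t$ and $t$. It is $\infty$ if there is no previous request. For a scale $m$, define the \emph{weight} of an age by
\[\omega_m(\alpha)=\frac{(n+1)^{z}-1}{n},\qquad\text{where } z=\min\Big\{1,\ \max\Big\{0,\frac{2(\alpha-k+1)}m\Big\}\Big\}.\]
The weight is $0$ for $\alpha<k$ and $1$ for $\alpha\ge k-1+m/2$. Blanks have weight $0$. With $\eta=2\ln(n+1)$,
\begin{equation}\label{eq:ramp}
0\le\omega_m(\alpha+1)-\omega_m(\alpha)\le\frac\eta m\Big(\omega_m(\alpha+1)+\frac1n\Big).
\end{equation}

Let $L$ be the number of scales, and let $H$ be the least positive integer with $2^H>14n^4\Delta(H+1)$. A \emph{type} is a triple $(c,m,i)$ of a \emph{copy} $c\in\{1,2\}$, a scale $m$, and a level $i\in\{0,\dots,H\}$. The number of types is $K=2L(H+1)=O(\log^2(n\Delta))$, and $K\ge8$. The two copies provide independence in the analysis.

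\PF{} draws $u$ from $\pi$ and, independently, a threshold $\Theta$ uniformly from $[KD,2KD]$. It then works as follows.
\begin{itemize}
\item Independently for each type $(c,m,i)$, position $t$ is \emph{marked} with probability $1-\exp(-\mu_t)$, where $\mu_t=\omega_m(\alpha_t)/(2^im)$.
\item A \emph{block} of this type is an interval $(a,b]$ between consecutive marks $a<b$ of this type. It is \emph{active} if $\gap_m((a,b])>\Theta$. This is known at time $b$.
\item The window start $s(t)$ is the largest $a$ among the active blocks $(a,b]$ with $b\le t$, or $0$ if there are none.
\item On request $t$, the algorithm first moves from $X_{s(t-1),t-1}$ to $X_{s(t-1),t}$. We call this the \emph{serving step}. It then moves to $X_{s(t),t}$ along a cheapest matching that leaves common points in place. If $s(t)\ne s(t-1)$, we call this a \emph{reset}.
\end{itemize}
Both steps end with $r_t$ occupied, and blanks have no influence. Runs on different sequences of equal length \emph{share their randomness} if they use the same $u$, the same $\Theta$, and the same uniform variable to decide each mark.

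\begin{theorem}[Competitiveness of \PF]\label{thm:comp}
\PF{} is $22\kappa$-competitive.
\end{theorem}
\begin{proof}
Fix $\Theta$ and the marks. Consider a reset caused by an active block $(a,b]$ of scale $m$. By Lemma~\ref{lem:gapdom}, from time $b$ on, $w^{k+4m}_{a,t}$ dominates the old work function, the new one, and $w_{0,t}$. By Lemma~\ref{lem:dom}(a), the reset costs at most $4mD$. By Lemma~\ref{lem:dom}(c), the increments $g_{a,t}$ up to the next reset sum to at most $16mD$ more than the increments $g_{0,t}$.

An active block $B$ of scale $m$ has $mD\le f_k(B)/K$ by Lemma~\ref{lem:gaps}(a). Blocks of one type are disjoint, so their values $f_k(B)$ sum to at most $\OPT$. Hence the sum of $mD$ over all active blocks is at most $\OPT$. The resets thus cost at most $4\,\OPT$. Together with~\eqref{eq:tele} we also get $\sum_tg_{s(t-1),t}\le18\,\OPT$. By Lemmas~\ref{lem:noise} and~\ref{lem:cost}, the serving steps cost at most $18\kappa\,\OPT$ in expectation.\qed
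\end{proof}

The proof of smoothness has three parts. We show that old requests are dropped soon, that an edit changes few active blocks, and that each such change has a small effect.

Let $\nxt_c(t)$ be the least right end of an active block of copy $c$ whose left end is at least $t$, or $T$ if there is no such block. Put $\Lambda=(K+1)(L(2K+6)+1)=O(\log^5(n\Delta))$.

\begin{lemma}[Forgetting]\label{lem:forget}
For every $t$, $c$ and fixed $\Theta$, we have $\E\,\tau((t,\nxt_c(t)])\le20(\Lambda+2)D$.
\end{lemma}
\begin{proof}
We claim that every interval $I$ with $\tau(I)\ge\Lambda D$ contains both marks of an active block of copy $c$ with probability at least $1/20$.

Cut $I$ from the left into shortest \emph{pieces} with $\tau\ge L(2K+5)D$. Each piece has $\tau\le L(2K+6)D$. By Lemma~\ref{lem:add}(d) and the choice of $\Lambda$, there are at least $K+1$ complete pieces. By Lemma~\ref{lem:gaps}(a), each piece $J$ has a scale $m$ with $\gap_m(J)\ge(2K+5)D$. We bound the total weight $\omega(J)=\sum_{t\in J}\omega_m(\alpha_t)$ from both sides.

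The piece contains at least $k+m$ distinct points by Lemma~\ref{lem:gaps}(c). The first request in $J$ to the $j$th of them has age at least $j-1$, so it has weight $1$ if $j\ge k+m/2$. Thus $\omega(J)\ge m/2$.

For the upper bound, cut $J$ from the left into longest phases with at most $k$ distinct points. A phase has at most $k$ requests of positive weight, since a repeated request within it has age less than $k$. Each phase but the last forces any $k$-schedule to move between its first request and the first request of the next phase. So there are at most $f_k(J)\Delta/D+1$ phases. Using $f_k(J)\le n\tau(J)$, $2K+6\le7L(H+1)$ and $k,L\le n$, we get
\[\omega(J)\le2n^2\Delta L(2K+6)\le14n^4\Delta(H+1)<2^H .\]

Hence $2^{i-1}\le\omega(J)/m<2^i$ for some level $i$. There are $K/2$ pairs $(m,i)$, so three pieces have the same pair. For the type $(c,m,i)$, the values $\mu_t$ in each of these pieces sum to a number in $[1/2,1)$. With probability at least $\exp(-1)(1-\exp(-1/2))^2>1/20$, the outer two pieces contain a mark and the middle one does not. In that case a block with both marks in $I$ contains the middle piece. By Lemma~\ref{lem:gaps}(b), its gap is at least $(2K+1)D>\Theta$. This proves the claim.

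Now cut $(t,T]$ from the left into shortest intervals with $\tau\ge\Lambda D$ and a remainder. The events of the claim are independent for these intervals. So $(t,\nxt_c(t)]$ meets at most $20$ parts in expectation. Every prefix of a part has $\tau\le(\Lambda+1)D$, and Lemma~\ref{lem:add}(d) completes the proof.\qed
\end{proof}

\begin{lemma}[Stability of the blocks]\label{lem:blocks}
Let $\sigma'$ arise from $\sigma$ by an elementary edit, and let the runs share their randomness. For each type of scale $m$, the expected number of intervals that are active blocks in exactly one of the runs is $O(\eta/m)$.
\end{lemma}
\begin{proof}
Let the edit put $r$ at position $e$, and let $e'$ be the next request to $r$, if any. Primes on $\alpha$ and $\mu$ refer to $\sigma'$. All values $\mu_t,\mu'_t$ are at most $1/m$, and the marks at $t$ differ with probability at most $|\mu_t-\mu'_t|$. In particular, they differ at each of $e$ and $e'$ with probability at most $1/m$.

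Let $N$ be the set of positions $t>e$, other than $e'$, that hold the first request after $e$ to their point. Then $|N|\le n$. Outside $N\cup\{e,e'\}$ the ages agree. For $t\in N$ we have $\alpha_t\le\alpha'_t\le\alpha_t+1$, and so by~\eqref{eq:ramp},
\begin{equation}\label{eq:mu}
0\le\mu'_t-\mu_t\le\frac\eta m\Big(\mu'_t+\frac1{nm}\Big).
\end{equation}

Let $Q$ be the longest interval starting at position $e+1$ that has at most $k$ distinct points. The first request to the $j$th distinct point after $e$ has age at least $j-1$. It therefore has weight $1$ in both sequences if $j\ge k+m/2$. So fewer than $m/2$ positions of $N$ lie beyond $Q$ and have $\mu_t\ne\mu'_t$. By~\eqref{eq:mu}, each of these differences is at most $2\eta/m^2$. Thus the marks differ at no more than $(2+\eta)/m$ positions outside $Q$ in expectation.

Inside $Q$ many marks may differ, but only two matter. A block with both marks in $Q$ is inactive by Lemma~\ref{lem:gaps}(c). So we may delete, in each run, all marks in $Q$ except the first and the last, without changing the active blocks.

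Suppose that the marks at $e'$ agree. Then every mark of $\sigma$ in $Q$ is a mark of $\sigma'$. The first marks in $Q$ can thus differ only if the first mark of $\sigma'$ is at some $t\in N$ that is unmarked in $\sigma$. Let $q_t$ be the probability that $\sigma'$ has no mark in $Q$ before $t$. Since $\mu'_t\le2(1-\exp(-\mu'_t))$, we have $\sum_{t\in Q}q_t\mu'_t\le2$. By~\eqref{eq:mu}, the first marks differ with probability at most
\[\frac1m+\sum_{t\in N\cap Q}q_t(\mu'_t-\mu_t)\le\frac{1+3\eta}m .\]
By symmetry, the same bound holds for the last marks.

The reduced sets of marks therefore differ in $O(\eta/m)$ elements in expectation. Adding or deleting one mark creates or destroys at most three blocks. A block that occurs in both runs has the same gap in both unless it contains $e$, and at most one does. By Lemma~\ref{lem:gaps}(d), the independent threshold $\Theta$ separates its two gaps with probability at most $3/(Km)$.\qed
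\end{proof}

To pass from one run to the other in small steps, we run the algorithm with a prescribed \emph{family} of active blocks, in which the blocks of each type are disjoint. Only $u$ is random in such a run.

\begin{lemma}[Effect of one change]\label{lem:change}
Let two runs with the same $u$ differ in one of the following ways.
\begin{enumerate}
\item[(A)] The families are equal, and the sequences are related by an elementary edit at $e$. Put $t_0=e$ and $\rho=1$.
\item[(B)] The sequences are equal, and one family has one additional block $(a,b]$, of scale $m$, with $\gap_m((a,b])>4D$. Put $t_0=b$ and $\rho=4m$.
\end{enumerate}
Let $t_2$ be $T$, or the right end of a common block whose left end is at least $t_0$. Then the configurations of the two runs differ in at most $\rho$ points after every step. The absolute differences of their expected costs at the individual positions sum to
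\begin{equation}\label{eq:change}
O\big(\kappa\rho\,(\tau((t_0,t_2])+KD)\big).
\end{equation}
\end{lemma}
\begin{proof}
Call a common block \emph{clearing} if its left end is at least $e$ in case (A), or at least $a$ in case (B). Let $t_1$ be the first time $t\ge t_0$ by which a clearing block has ended, or $T$ if there is none. Then $t_1\le t_2$. The runs coincide before position $t_0$. They coincide again once a clearing block has been taken into account, because they then have the same window start and the same requests in the window.

In between, the two work functions in use are dominated by a common work function $w^+$ with $\rho$ extra servers. In case (A) this is Lemma~\ref{lem:edit}, as the common window start is less than $e$. In case (B) it is Lemma~\ref{lem:gapdom}, as both window starts are at most $a$. The claim on configurations follows from Lemma~\ref{lem:dom}(a).

A reset at a time in $[t_0,t_1)$ is caused by a block that contains position $t_0$. Each type has at most one such block. So there are at most $K+1$ times in $[t_0,t_1]$ at which either run resets. At each of them, the configurations before the reset differ in at most $\rho$ points, and so do those after it. The reset costs therefore differ by at most $2\rho D$. The serving steps at $t_0$ differ in cost by at most $D$.

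The reset times cut $(t_0,t_1]$ into at most $K+1$ intervals. Within one such interval $J$, the serving steps of the runs use fixed work functions $w$ and $\tilde w$. By Lemmas~\ref{lem:cost} and~\ref{lem:dom}(b), the absolute differences of their expected costs sum to at most
\begin{equation}\label{eq:serve}
\int\sum_{t\in J}|g_t-\tilde g_t|\,S\,du\le\int\sum_{t\in J}\big((g_t-g_t^+)+(\tilde g_t-g_t^+)\big)S\,du\le2\kappa\rho\,(\tau(J)+2D).
\end{equation}
By Lemma~\ref{lem:add}(d), the values $\tau(J)$ sum to at most $\tau((t_0,t_2])+(K+1)D$.\qed
\end{proof}

\begin{theorem}[Smoothness of \PF]\label{thm:smooth}
\PF{} is strongly $O(\kappa D\log^8(n\Delta))$-smooth. If two sequences differ in $\delta$ positions and the runs share their randomness, then at each fixed time their configurations differ in $O(\delta\log^3(n\Delta))$ points in expectation.
\end{theorem}
\begin{proof}
Let $\sigma'$ arise from $\sigma$ by an elementary edit. Let $\B_c$ and $\B'_c$ be the active blocks of copy $c$ for $\sigma$ and $\sigma'$, and let $m(B)$ be the scale of a block $B$. Summing Lemma~\ref{lem:blocks} over the types gives
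\begin{equation}\label{eq:total}
\E\sum_{c=1}^2\ \sum_{B\in\B_c\triangle\B'_c}m(B)=O(K\eta).
\end{equation}
We transform one run into the other in three stages:
\[(\sigma,\B_1\cup\B_2)\ \to\ (\sigma',\B_1\cup\B_2)\ \to\ (\sigma',\B'_1\cup\B_2)\ \to\ (\sigma',\B'_1\cup\B'_2).\]
The first stage is a change of kind (A). In each later stage we first remove the obsolete blocks and then add the new ones, one at a time. This keeps the blocks of each type disjoint. These are changes of kind (B), since by Lemma~\ref{lem:gaps}(d) every block involved has a gap of more than $KD-3D>4D$ in $\sigma'$.

In Lemma~\ref{lem:change} we take $t_2=\nxt_c(t_0)$ for a copy $c$ that the current stage leaves unchanged. This refers to $\B_2$ in the first two stages and to $\B'_1$ in the third. Given $\Theta$, that family is independent of the changes made in the stage. So, conditioned on $\Theta$ and on these changes, Lemma~\ref{lem:forget} gives $\E\,\tau((t_0,t_2])=O(\Lambda D)$. By Lemma~\ref{lem:gaps}(d), it does not matter whether $\tau$ is measured in $\sigma$ or in $\sigma'$.

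Each change thus contributes $O(\kappa\rho\Lambda D)$ in expectation. By~\eqref{eq:total}, the values $\rho$ sum to $O(K\eta)$ in expectation. The triangle inequality gives
\[\sum_t|A_t(\sigma)-A_t(\sigma')|=O(\kappa K\eta\Lambda D)=O(\kappa D\log^8(n\Delta)).\]
The number of points in which the configurations differ is at most the sum of the values $\rho$, whose expectation is $O(K\eta)=O(\log^3(n\Delta))$.\qed
\end{proof}

\section{Smoothness on General Metrics and in Weighted Paging}

\subsection{General Metrics}

We use the following theorem of Fakcharoenphol, Rao and Talwar~\cite{FRT}. Let $i_0=\lceil\log_2D\rceil$. There is a random sequence of partitions $(\mathcal P_i)_{i\le i_0}$ of $V$ such that $\mathcal P_{i_0}=\{V\}$, each $\mathcal P_{i-1}$ refines $\mathcal P_i$, and the classes of $\mathcal P_i$ have diameter at most $2^i$. Moreover, for $x\ne y$, the least level $i(x,y)$ at which $x$ and $y$ share a class satisfies $\E\,2^{i(x,y)}=O(\log n)\,d(x,y)$. We reduce the depth by contracting heavy paths, much as in~\cite{BBMN}.

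\begin{lemma}[Shallow trees]\label{lem:tree}
There is a random rooted tree on $V$, with edge lengths given by $d$, whose root paths have at most $\log_2n$ edges and whose path metric $d'$ satisfies $d\le d'\le8D$ and $\E\,d'(x,y)=O(\log n)\,d(x,y)$.
\end{lemma}
\begin{proof}
The \emph{leader} of a singleton class is its point. The leader of any other class is the leader of a largest subclass on the next lower level. The root is the leader of $V$. The parent of any other point $x$ is the leader of the smallest class that contains $x$ and is not led by $x$.

The largest class led by the parent is at least twice as large as the largest class led by $x$. This bounds the depth. The leaders of the classes that contain $x$ form the path from $x$ to the root. Up to level $i$, the edges of this path lie in classes of distinct levels at most $i$, so their total length is at most $2^{i+1}$. Hence $d'(x,y)\le2^{i(x,y)+2}\le8D$. Finally, $d\le d'$ by the triangle inequality.\qed
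\end{proof}

\begin{theorem}[Competitiveness and smoothness on every metric]\label{thm:main}
On every $n$-point metric space there is a randomized $k$-server algorithm that is $O(\log^2n\log\log n)$-competitive and strongly $O(D\log^{10}(n\Delta))$-smooth. Under shared randomness, $\delta$ edits change its configuration at each fixed time in $O(\delta\log^3(n\Delta))$ points in expectation.

There is also an algorithm with the same competitive ratio that is $(1,O(\delta D\log n\log\log n))$-smooth.
\end{theorem}
\begin{proof}
Draw the tree of Lemma~\ref{lem:tree} before the first request, and run \PF{} on it. Servers travel edge by edge along the tree, so their costs in $d$ are exactly their costs in $d'$. The tree has diameter at most $8D$, aspect ratio at most $8\Delta$, and $\kappa=O(\log n\log\log n)$. Its expected optimum is $O(\log n)\,\OPT$. Apply Theorems~\ref{thm:comp} and~\ref{thm:smooth} to each tree and average. For the last claim, use Corollary~\ref{cor:pad} instead.\qed
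\end{proof}

\subsection{Weighted Paging}

Now there are $n$ pages, the cache is initially empty, and a fault on page $r$ costs $\wt(r)\in[1,W]$. Here we can bound the difference between the actual runs, and not only between their expected costs. Let $C_t(\sigma)$ be the random cost at position $t$, that is, $\wt(r_t)$ for a fault and $0$ otherwise.

\begin{theorem}[Smoothness of the fault sequence]\label{thm:paging}
There is an $O(\log n)$-competitive algorithm for weighted paging that loads pages only when they are requested and has the following property. If $\sigma$ and $\sigma'$ differ in $\delta$ positions, then under shared randomness
\[\E\sum_t|C_t(\sigma)-C_t(\sigma')|=O(\delta\,W\log^9(nW)).\]
\end{theorem}
\begin{proof}
Run \PF{} on the star whose leaves are the pages, with $\ell_r=\wt(r)/2$ and all servers initially at the root. Here $h=1$, $\kappa=O(\log n)$, $D\le W$ and $\Delta\le2W$. Load a page when it is requested, and evict it as soon as its leaf is unoccupied. The cache then holds at most $k$ pages.

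Before a fault on $r$, a server has entered the leaf $r$ since the previous request to $r$, or since the start. So the faults cost at most twice the movement. The optimal movement is at most the optimal paging cost. Theorem~\ref{thm:comp} now gives the competitive ratio.

For smoothness, we show that in Lemma~\ref{lem:change} the expected sum of the absolute differences of the $C_t$ also obeys~\eqref{eq:change}, with $KD$ replaced by $KW$. The proof of Theorem~\ref{thm:smooth} then applies unchanged. In case (A), the edited request and the next request to its page contribute at most $2W$. Every other request has the same previous request to its page in both runs.

A serving step never brings a server to a page that is not being requested. So a repeated request $t$ is a hit exactly if its leaf is occupied at the following \emph{checkpoints} since the previous request to that page: just before each reset of either run, and at the end of position $t-1$. If the outcomes differ, then the leaf is occupied in exactly one run at some checkpoint.

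The runs can differ before at most $K+1$ resets, each time on at most $2\rho$ leaves. Each such pair of a reset and a leaf accounts for at most one request. This contributes at most $2\rho(K+1)W$.

It remains to consider the checkpoint at the end of position $t-1$, for $t$ in one of the intervals $J$ from the proof of Lemma~\ref{lem:change}. Let $r=r_t$, and let $\xi$ be the path direction whose only non-zero entry is $\xi_r=-2R$. Then $\theta_\xi$ equals $-\wt(r)$ at $r$ and $0$ elsewhere. By Lemma~\ref{lem:swap} and~\eqref{eq:parts}, every work function satisfies
\[\wt(r)\Pr[r\notin X_{t-1}]=\int g_t\,\partial_\xi\pi\,du .\]
Apply this to $w$ and to $w^+$. Since $X_{t-1}\subseteq X^+_{t-1}$ and $g_t\ge g_t^+$,
\[\wt(r)\Pr[r\in X^+_{t-1},\ r\notin X_{t-1}]\le\int(g_t-g_t^+)\,S\,du ,\]
and the same holds for $\tilde w$. If $r$ is occupied in exactly one run, then one of these two events occurs. So the contribution of $J$ is bounded by the middle term of~\eqref{eq:serve}.\qed
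\end{proof}

For unit weights and $n=k^{O(1)}$, the ratio is $O(\log k)$ and an edit changes the outcome of $O(\log^9k)$ requests in expectation. Every competitive deterministic algorithm has ratio at least $k$ and can incur $k+1$ additional faults per edit~\cite{RS}.

\section{Discussion}

On finite metric spaces, strong smoothness is compatible with a competitive ratio that is nearly optimal in terms of $n$, and the effect of an edit need not grow with $k$. The proof rests on two facts about work functions. The expected movement of a perturbed minimizer is a linear function of the increase of the minimum. And a gap among the values of additional servers limits the influence of the past to a few servers.

Several questions remain open. Our bounds depend on $n$, and the bound on strong smoothness also depends on $\Delta$. Can both be replaced by $k$, as for competitiveness alone~\cite{OAI}? \PF{} makes moves that a lazy algorithm would postpone or shorten, and we do not know whether its lazy version is smooth. Finally, we charge every edit in units of the diameter. It would be desirable to charge less for an edit that moves a request only a short distance.

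\begin{thebibliography}{99}
\bibitem{ALST} Abernethy, J., Lee, C., Sinha, A., Tewari, A.: Online linear optimization via smoothing. In: COLT (2014)
\bibitem{BBMN} Bansal, N., Buchbinder, N., M\k{a}dry, A., Naor, J.: A polylogarithmic-competitive algorithm for the $k$-server problem. J. ACM 62(5) (2015)
\bibitem{BBN} Bansal, N., Buchbinder, N., Naor, J.: A primal-dual randomized algorithm for weighted paging. J. ACM 59(4) (2012)
\bibitem{BEZ} Brandt, M., Eur, C., Zhang, L.: Tropical flag varieties. Adv. Math. 384 (2021)
\bibitem{BCR} Bubeck, S., Coester, C., Rabani, Y.: The randomized $k$-server conjecture is false! In: STOC (2023)
\bibitem{BCLLM} Bubeck, S., Cohen, M.B., Lee, Y.T., Lee, J.R., M\k{a}dry, A.: $k$-server via multiscale entropic regularization. In: STOC (2018)
\bibitem{CKZ} Coester, C., Koutsoupias, E., Zbysi\'nski, M.: The $k$-server conjecture is true. arXiv:2609.15979 (2026)
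\bibitem{Col} Colussi, L.: Work function algorithm can forget history without losing competitiveness. arXiv:1203.4920 (2012)
\bibitem{FRT} Fakcharoenphol, J., Rao, S., Talwar, K.: A tight bound on approximating arbitrary metrics by tree metrics. J. Comput. Syst. Sci. 69(3) (2004)
\bibitem{KV} Kalai, A., Vempala, S.: Efficient algorithms for online decision problems. J. Comput. Syst. Sci. 71(3) (2005)
\bibitem{KP} Koutsoupias, E., Papadimitriou, C.H.: On the $k$-server conjecture. J. ACM 42(5) (1995)
\bibitem{KY} Kumabe, S., Yoshida, Y.: Lipschitz continuous algorithms for graph problems. In: FOCS (2023)
\bibitem{MMS} Manasse, M.S., McGeoch, L.A., Sleator, D.D.: Competitive algorithms for server problems. J. Algorithms 11(2) (1990)
\bibitem{OAI} OpenAI: Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, github.com/openai/math (2026)
\bibitem{Pac} Pacut, M., Parham, M., Rybicki, J., Schmid, S., Suomela, J., Tereshchenko, A.: Temporal locality in online algorithms. arXiv:2102.09413 (2021)
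\bibitem{Pugh} Pugh, W.: Skip lists: a probabilistic alternative to balanced trees. Commun. ACM 33(6) (1990)
\bibitem{RS} Reineke, J., Salinger, A.: On the smoothness of paging algorithms. Theory Comput. Syst. 62(2), 366--418 (2018). We refer to the version arXiv:1510.03362
\bibitem{Sel} Sellke, M.: Chasing convex bodies optimally. In: SODA (2020)
\bibitem{Sha} Shapley, L.S.: Complements and substitutes in the optimal assignment problem. Naval Res. Logist. Q. 9(1) (1962)
\bibitem{VY} Varma, N., Yoshida, Y.: Average sensitivity of graph algorithms. In: SODA (2021)
\end{thebibliography}
\end{document}
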